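\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Fl{\mathbb{F}_\ell}
\def\KK{\mathbb{K}}
\def\K{\mathcal{K}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\G{\Gamma}
\def\wt{\widetilde}
\def\ol{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

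\title{Torsion and Splitting in the Solvable Filtration of Knot Concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\C^\circ$ be the subgroup of the knot concordance group formed by the knots whose Alexander polynomial has no cyclotomic factor. We prove that the quotient of $\C^\circ$ by the intersection of the rational Cochran-Orr-Teichner filtration is isomorphic to $\Z^\infty\oplus\Z_2^\infty$. In particular an element of $\C^\circ$ of odd order is rationally $(n)$-solvable for every $n$.

We also prove that if $K\,\sharp\,J$ is slice, the two Alexander polynomials are coprime, and one of them has no cyclotomic factor, then $K$ and $J$ are each rationally $(n)$-solvable for every $n$. Both statements have finite versions which lose one step of the filtration. They come from a rigidity theorem for metabolisers in solvable covers of 4--manifolds.
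\end{abstract}

\maketitle

\section{Introduction}

Our knots are oriented and lie in $S^3$. The \emph{knot concordance group} $\C$ consists of knots under connected sum, modulo those which bound a locally flat disc in the 4--ball. We address two questions about its structure. The first, due to Fox and Milnor \cite{FM}, is whether $\C$ has torsion of order other than two. The second is whether $K$ and $J$ must be slice when $K\,\sharp\,J$ is slice and their Alexander polynomials are coprime. An affirmative answer to the second has been conjectured; see \cite{KKK,ChaPrimary}. Levine \cite{Levine} settled both questions for the algebraic concordance group, which is $\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^\infty$ and in which coprime sums do split.

Levine's group is the quotient $\C/\F_{(0.5)}$ in the filtration by $(n)$-solvable knots of Cochran, Orr and Teichner \cite{COT}. Powell \cite{Powell} set out to compute the deeper quotient $\C/\F_{(1.5)}$. He mapped it to a group of chain complexes, and asked how close this map is to a rational isomorphism. Our purpose is to determine what kind of group the whole filtration sees.

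We use the rational version $\F^r_{(n)}\supseteq\F_{(n)}$ of the filtration, defined with the rational derived series and rational coefficients (Definition \ref{defn:solution}). These are the coefficients in which the higher order obstructions of \cite{COT,CT,CHL} are computed. Put $\F^r_{(\omega)}:=\bigcap_n\F^r_{(n)}$. Call a knot \emph{non-cyclotomic} if no root of its Alexander polynomial is a root of unity, or equivalently if all its cyclic branched covers are rational homology spheres. Such knots form a subgroup $\C^\circ\subset\C$.

\begin{theorem}\label{thm:main}
For each $n\ge1$ there are a group $\A_n$, which is a direct sum of copies of $\Z$ and $\Z_2$, and a homomorphism $\theta_n\colon\C^\circ\to\A_n$ such that
\[\C^\circ\cap\F^r_{(n+1)}\subseteq\ker\theta_n\subseteq\F^r_{(n)}.\]
Moreover
\[\C^\circ/(\C^\circ\cap\F^r_{(\omega)})\cong\Z^\infty\oplus\Z_2^\infty.\]
\end{theorem}

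\begin{corollary}
Let $K$ be non-cyclotomic, $n\ge1$ and $q\ne0$. If $qK\in\F^r_{(n+1)}$, then $2K\in\F^r_{(n)}$, and if $q$ is odd then $K\in\F^r_{(n)}$. Thus if $K$ has finite order in $\C$ then $2K\in\F^r_{(\omega)}$, and if it has odd order then $K\in\F^r_{(\omega)}$. An infinitely divisible element of $\C^\circ$ also lies in $\F^r_{(\omega)}$.
\end{corollary}

\begin{theorem}\label{thm:coprime}
Let $K$ and $J$ have coprime Alexander polynomials, with $J$ non-cyclotomic, and let $n\ge1$. If $K\,\sharp\,J\in\F^r_{(n+1)}$, then $K,J\in\F^r_{(n)}$. In particular, if $K\,\sharp\,J$ is slice then $K,J\in\F^r_{(\omega)}$.
\end{theorem}

We do not prove that any knot is slice: whether the filtration has trivial intersection is a separate open problem. Our method also leaves the following open.

\begin{question}
Do these theorems hold without the hypothesis on cyclotomic factors? Do they hold for the integral filtration $\F_{(n)}$?
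\end{question}

Earlier work on the deep part of the filtration exhibits subgroups, generated by carefully chosen satellite knots. Cochran and Teichner \cite{CT} found elements of infinite order at each level. Cochran, Harvey and Leidy found copies of $\Z^\infty$ and $\Z_2^\infty$ \cite{CHL,CHL2}, and families distinguished by sequences of polynomials \cite{CHLfractal}. Theorem \ref{thm:main} is a statement in the other direction, about every non-cyclotomic knot. It resembles Bonahon's computation of the cobordism group of surface automorphisms \cite{Bonahon}.

The closest predecessors of Theorem \ref{thm:coprime} show that particular obstructions vanish on coprime summands. S.-G.~Kim \cite{Kim} treated Casson-Gordon invariants. S.-G.~Kim and T.~Kim treated metabelian $\rho$-invariants \cite{KK1}, and higher order ones under a splitting hypothesis on the higher Blanchfield forms \cite{KK2}. With M.~H.~Kim they treated $\rho$-invariants of order $n$ for summands assumed to be $(n)$-solvable \cite{KKK}. We construct the solutions themselves.

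The main new ingredient is Theorem \ref{thm:pairing}. It says that the kernel on first homology, from the boundary of a suitable cover of a solution to its interior, is generated by classes which involve at most two boundary components. The proof starts from the congruence between Casson-Gordon signatures \cite{CG} and the linking form, which Livingston and Naik \cite{LN} used to obstruct 4--torsion. We use averaged signatures, which are $L^{(2)}$-signatures for groups with torsion as in \cite{ChaOrr}. We also borrow the F{\o}lner approximation method of \cite{DM}, and the finite difference argument from the Darmois-Skitovich theorem in probability.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} defines rational solutions and records the duality in their covers. Section \ref{sec:signatures} shows that averaged Casson-Gordon signatures are never degenerate; this is where cyclotomic factors have to be excluded. Section \ref{sec:pairing} proves the rigidity theorem. In Section \ref{sec:splitting} we use it to split solutions, proving Theorem \ref{thm:coprime}. Section \ref{sec:atoms} constructs $\A_n$ and proves Theorem \ref{thm:main}.

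\section{Preliminaries}\label{sec:prelim}

\subsection{Rational solutions and their relations}

Write $M_K$ for the zero surgery on $K$, $\wt M_K$ for its infinite cyclic cover, and $H_K:=H_1(\wt M_K;\Q)$. We identify $M_{-K}$ with $-M_K$, keeping the same meridian. The rational derived series of a group $\pi$ is given by $\pi_r^{(0)}=\pi$ and $\pi_r^{(n+1)}=\ker(\pi_r^{(n)}\to H_1(\pi_r^{(n)};\Q))$. The quotients $\pi/\pi^{(n)}_r$ are poly-(torsion-free abelian), or PTFA.

\begin{definition}\label{defn:solution}
An \emph{$(n)$-solution} for $(K_1,\dots,K_s)$, $s\ge1$, is a compact connected oriented smooth 4--manifold $W$, with $\partial W=\bigsqcup M_{K_i}$ and fundamental group $\pi$, such that:
\begin{enumerate}
\item[(a)] $H_1(W;\Q)\cong\Q$, and a homomorphism $\phi\colon\pi\to\Z$ sends every meridian to $1$;
\item[(b)] $\chi(W)=2m$, and there are $l_1,\dots,l_m,d_1,\dots,d_m\in H_2(W;\Q[\pi/\pi_r^{(n)}])$ with equivariant intersection numbers $\lambda(l_i,l_j)=0$ and $\lambda(l_i,d_j)=\delta_{ij}$.
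\end{enumerate}
A knot is \emph{rationally $(n)$-solvable}, written $K\in\F^r_{(n)}$, if $(K)$ has an $(n)$-solution.
\qed\end{definition}

When $s=1$ we have $\chi(W)=b_2(W)$. Rational solutions in \cite[Section~4]{COT} may also have a multiplicity, which (a) requires to be one. Smoothness is no restriction, because a topological 4--manifold can be smoothed after connected sum with $*\mathbb{CP}^2\,\sharp\,\ol{\mathbb{CP}^2}$, if necessary, and copies of $S^2\times S^2$ \cite[Section~8.6]{FQ}. So slice knots and $(n)$-solvable knots lie in $\F^r_{(n)}$.

After choosing lifts of base points, we may form
\[P(W):=\ker\Big(\bigoplus H_{K_i}\to H_1(W;\Q[t^{\pm1}])\Big).\]
A subspace obtained in this way from an $(n)$-solution is called an \emph{$(n)$-relation} on $(K_1,\dots,K_s)$.

\begin{lemma}\label{lemma:relations}
\begin{enumerate}
\item The subspace $\{(x,-x)\}$ is an $(n)$-relation on $(K,-K)$, and $\{(x,y,-x-y)\}$ is one on $(K,J,-(K\,\sharp\,J))$, where $H_{K\sharp J}=H_K\oplus H_J$.
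\item An $(n)$-relation $P$ on $(K_i)$ is also one on $(-K_i)$, denoted $\ol P$. A direct sum of $(n)$-relations is an $(n)$-relation.
\item If $P$ is an $(n)$-relation on $(K,-K,K_3,\dots,K_s)$, $s\ge3$, then its \emph{contraction} $\{z\mid(x,-x,z)\in P\text{ for some }x\}$ is one on $(K_3,\dots,K_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) use $M_K\times I$, and the cobordism obtained by gluing $M_K\times I$ to $M_J\times I$ along neighbourhoods of meridians. Both have $\chi=0$. For $\ol P$, reverse the orientation.

The union of two solutions along one boundary component is a solution, provided that some boundary remains, since $\chi$ is additive and the rational derived series is functorial. By the Mayer-Vietoris sequence, its relation is the contraction of the direct sum of the two relations. To obtain a direct sum, drill an interior meridian out of each solution and glue along the two copies of $S^1\times S^2$. For (3), use (1) to merge $K$ and $-K$ into one boundary component, both in $P$ and in $\{(x,-x)\}$, and glue along that component.
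\end{proof}

Consequently $\F^r_{(n)}$ is a subgroup of $\C$, and a tuple has an $(n)$-solution exactly when its sum lies in $\F^r_{(n)}$.

\subsection{Duality in solvable covers}

Fix a capped-off Seifert surface in $M_K$. Its lifts to $\wt M_K$ are indexed by integers, called \emph{levels}. The part $\wt M_K[a,a']$ between two levels is a \emph{segment} of length $a'-a$.

A rational 1--cycle $x$ in $\wt M_K$ bounds locally finite chains $x^+$ and $x^-$ whose levels are bounded below and above respectively. Put
\[\omega(x,y):=(x^+-x^-)\cdot y.\]
This is Milnor's non-singular, skew-symmetric, $t$-invariant form on $H_K$ \cite{Milnor}. The series $\sum_k(x^\pm\cdot t^ky)t^k$ are the two Laurent expansions of a rational function representing the Blanchfield pairing of $x$ and $y$.

Let $W$ be an $(n)$-solution, $n\ge1$. A \emph{coefficient system of depth $n$} is an epimorphism $\psi\colon\pi\to\G$ onto a PTFA group, which kills $\pi_r^{(n)}$ and through which $\phi$ factors. Let $\wt W$ be the associated cover, put $\G_0:=\ker(\phi\colon\G\to\Z)$, and let $\KK\subset\K$ be the Ore skew fields of $\Q\G_0\subset\Q\G$. By \cite[Propositions~2.9--2.11]{COT} and duality, $H_*(\partial W;\K)=0$ and $H_*(W;\K)$ is concentrated in degree two. So the $l_i,d_i$ are a basis of $H_2(W;\K)$. Their intersection matrix is invertible over $\Q\G$. By adding a combination of them, we can therefore make any relative 2--cycle of $\wt W$ orthogonal to them all. We call such a relative cycle \emph{normalised}.

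Say that $\psi$ is \emph{peripherally cyclic} if each $\pi_1(M_{K_i})$ has cyclic image. In that case $\partial\wt W=\bigsqcup_{b\in\B}\wt M_b$, where each $\wt M_b$ is a copy of some $\wt M_{K_i}$, and $\G_0$ acts freely on $\B$ with $s$ orbits. An element $\tau\in\G$ which fixes $b$ acts on $\wt M_b$ as $t^{\phi(\tau)}$. Put
\[H_b:=H_1(\wt M_b;\Q),\quad H:=\bigoplus_{b\in\B}H_b,\quad\cP:=\ker(H\to H_1(\wt W;\Q)),\quad\cQ:=\cP^\perp\subseteq H,\]
where $H$ carries the orthogonal sum $\omega$ of the Milnor forms.

\begin{lemma}\label{lemma:duality}
Let $\psi$ be peripherally cyclic.
\begin{enumerate}
\item For $p\in\cP$ there are a compact set $\Omega\subset\wt W$ and a class $c\in H^1(\wt W\setminus\Omega;\Q)$ with the following restrictions to the boundary. If $\wt M_b$ misses $\Omega$, then $c$ vanishes on it. Otherwise $c$ vanishes at the levels below $\Omega$, and equals $\omega(p_b,\cdot)$ at the levels above $\Omega$.
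\item We have $\cP\subseteq\cQ=\cQ^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=\partial S$ with $S$ normalised. Then $S-p^+$ is a cycle with coefficients in the Novikov ring $\Q\G_0((t))$, which is contained in the skew field $\KK((t))\supset\K$. It is orthogonal to a basis of $H_2(W;\KK((t)))$, so it vanishes in that group. Hence it has zero intersection with every class in $H_2(\wt W,\partial\wt W;\Q)$. By Poincar\'e duality it bounds a locally finite rational 3--chain $T^+$. Let $\Omega$ be the support of $S$ and let $c$ be dual to $T^+$, with the appropriate sign. This proves (1).

In the same way $S-p^-=\partial T^-$. The class dual to $T^+-T^-$ extends $\pm\omega(p,\cdot)$ over $\wt W$, so $\cP\subseteq\cQ$.

Now $H$ is a finitely generated free $\Q\G_0$-module, with the non-singular form $\sum_{g\in\G_0}\omega(x,gy)g$. By flatness, $\KK\otimes\cP$ is the kernel of the map
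\[j\colon H_1(\partial W;\KK[t^{\pm1}])\to H_1(W;\KK[t^{\pm1}])\]
of torsion modules over a principal ideal domain. As in \cite[Theorem~4.4]{COT}, duality identifies $\ker j$ with the image of $H^2(W)\to H^2(\partial W)$. This contains the image of $\Ext^1(j,\KK[t^{\pm1}])$, so $\dim_\KK\ker j\ge\dim_\KK\im j$. The isotropic subspace $\KK\otimes\cP$ is thus a Lagrangian. It follows that $\cQ=H\cap(\KK\otimes\cP)$ is isotropic, and $\cQ\subseteq\cQ^\perp\subseteq\cP^\perp=\cQ$.
\end{proof}

For $\G=\Z$ we recover the fact that $P(W)$ is a Lagrangian. In general $H$ has infinite dimension, and the equality $\cP=\cQ$ will need a separate proof.

\section{Averaged Casson-Gordon Signatures}\label{sec:signatures}

In this section we attach a real number to each character of prime power order on an Alexander module, and show that the resulting function cannot be constant along large subspaces.

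For a closed oriented 3--manifold $Z$ and a character $\alpha\colon H_1(Z;\Z)\to U(1)$, let $\rho(Z,\alpha)$ be the Atiyah-Patodi-Singer invariant. We write characters additively. Let $|Z|$ denote the number of simplices in a triangulation. In each argument the triangulations will have uniformly bounded vertex degree, and implied constants may depend on the bound. We use the following facts. The first three follow from \cite{APS}.

\begin{enumerate}
\item[(R1)] If $(Z,\alpha)=\partial(Y,\alpha)$, then $\rho(Z,\alpha)=\sign Y-\sign_\alpha Y$.
\item[(R2)] For $\alpha'$ near $\alpha$, we have $|\rho(Z,\alpha')-\rho(Z,\alpha)|\le1+2\dim H_*(Z;\mathbb{C}_\alpha)$. If this homology vanishes then $\rho$ is continuous at $\alpha$.
\item[(R3)] We have $\rho(Z,\alpha)\equiv\pm2\lk(\alpha,\alpha)$ modulo $\Z$, with a universal sign. Here $\lk$ is the non-singular linking form on the characters of the torsion subgroup of $H_1(Z;\Z)$. Compare \cite{CG,LN}.
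\item[(R4)] We have $\rho(Z,\alpha)=O(|Z|)$, uniformly in $\alpha$.
\end{enumerate}

Fact (R4) is the Cheeger-Gromov estimate \cite{ChG,Ram}, applied to a metric of bounded geometry and volume $O(|Z|)$. Indeed, in the heat kernel integral for the eta invariant of the odd signature operator $D$, the times at least one contribute at most $\operatorname{Tr}e^{-D^2}=O(|Z|)$. At times $s\le1$ the twisted and untwisted integrands differ by $O(e^{-c/s}|Z|)$ for some $c>0$.

\begin{lemma}\label{lemma:paste}
Cut $Z$ along a closed simplicial surface $\Sigma$, and reglue the boundary components in pairs, by orientation reversing simplicial isomorphisms covered by isomorphisms of the flat bundles. Then $\rho$ changes by $O(|\Sigma|)$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the cut-open manifold. In $Z_0\times[0,3]$, identify $\partial Z_0\times[0,1]$ by the old gluing and $\partial Z_0\times[2,3]$ by the new one. The boundary consists of the old and new manifolds and a union of mapping tori with $O(|\Sigma|)$ simplices. With or without twisting, the image of $H_2(Z_0)$ is isotropic and has codimension $O(|\Sigma|)$. Now apply (R1) and (R4).
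\end{proof}

Let $K$ be non-cyclotomic. Call a prime $\ell$ \emph{good} for $K$ if it does not divide the leading coefficient of the Alexander polynomial, and $\omega$ takes values in $\Z_{(\ell)}$ on $\Lambda_K:=H_1(\wt M_K;\Z_{(\ell)})$. All but finitely many primes are good, and for these $\Lambda_K$ is a $t$-invariant lattice in $H_K$. Fix a good $\ell$. An \emph{$\ell$-character} is a homomorphism to
\[\T:=\Q/\Z_{(\ell)}=\Q_\ell/\Z_\ell\subset U(1).\]
For an $\ell$-character $\alpha$ on a finite complex $X$, reduction of the twisted chain complex modulo the prime above $\ell$ gives
\begin{equation}\label{eq:modl}
\dim H_i(X;\mathbb{C}_\alpha)\le\dim H_i(X;\Fl).
\end{equation}

Since $H_*(\wt M_K;\Fl)$ is finite dimensional, the Mayer-Vietoris sequence bounds the $\Fl$-Betti numbers of segments independently of their length. By (\ref{eq:modl}), their Betti numbers twisted by an $\ell$-character $\xi$ of $\Lambda_K$ are bounded independently of $\xi$. Passing to the limit, so are those of $\wt M_K$.

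The character $\xi$ has finite order, so it is fixed by some $t^r$. Let $M_r$ be the $r$-fold cyclic cover of $M_K$. For $z\in\mathbb{C}^*$, extend $\xi$ to a character $\xi_z$ of $M_r$ by sending the lifted meridian to $z$. By the Wang sequence, the twisted Betti numbers of $M_r$ and the cardinality of
\[E_r(\xi):=\{z\in\mathbb{C}^*\mid H_*(M_r;\mathbb{C}_{\xi_z})\ne0\}\]
are bounded independently of $r$ and $\xi$. By (R2) and (R3), $z\mapsto\rho(M_r,\xi_z)$ is a step function on the unit circle, with bounded integer jumps, all located in $E_r(\xi)$.

\begin{definition}
The \emph{averaged signature} of $\xi$ is
\[\sigma(\xi):=\frac1r\int_{U(1)}\big(\rho(M_r,\xi_z)-\rho(M_r,0_z)\big)\,dz,\]
where the circle has total measure one.
\qed\end{definition}

When $r$ divides $L$, pushing the flat bundle forward along $M_L\to M_r$ gives
\begin{equation}\label{eq:long}
\rho(M_L,\xi_z)=\sum_{w^{L/r}=z}\rho(M_r,\xi_w)-\sum_{w^{L/r}=1}\rho(M_r,0_w)=L\sigma(\xi)+O(1).
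\end{equation}
So $\sigma(\xi)$ does not depend on $r$. It is $t$-invariant, changes sign with the orientation, and vanishes for $\xi=0$.

\begin{lemma}\label{lemma:segments}
Suppose that $Z$ consists of $k$ disjoint segments of lengths $L_j$ and $e$ further simplices. Let $\xi_j$ be $\ell$-characters of the corresponding lattices, drawn from a fixed finite set. If a character $\alpha$ of $Z$ restricts to $\xi_j$ on the $j$th segment, then
\[\rho(Z,\alpha)=\sum_jL_j\sigma(\xi_j)+O(e+k).\]
The same holds if the restrictions of $\alpha$ are sufficiently close to the $\xi_j$. The required closeness may depend on $Z$, but the implied constant does not.
\end{lemma}

\begin{proof}
Shorten each segment by a bounded amount, so that its length is a multiple of the period of $\xi_j$. Cut it out, close it up to some $M_L$, and glue together the two surfaces left behind. Lemma \ref{lemma:paste}, (R4) and (\ref{eq:long}) give the first assertion. For such $\alpha$ we have $\dim H_*(Z;\mathbb{C}_\alpha)=O(e+k)$, so by (R2) the estimate holds on an open set containing all such $\alpha$. The second assertion follows since $H^1(Z;U(1))$ is compact.
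\end{proof}

Now take finitely many non-cyclotomic knots for which $\ell$ is good, and let $H$ be the sum of their rational Alexander modules. An element $\xi$ of $H^*:=\Hom_\Q(H,\Q_\ell)$ determines an $\ell$-character on each lattice, and all tuples of $\ell$-characters arise in this way. Write $\sigma(\xi)$ for the sum of their averaged signatures.

Averaging seems to destroy the congruence (R3), since the positions of the jumps contribute to the integral. However, these positions transform linearly under Galois conjugation, while the linking form is quadratic. The two contributions therefore cannot cancel.

\begin{proposition}\label{prop:nondegenerate}
Let $U,X\subseteq H^*$ be $\Q_\ell$-subspaces invariant under a positive power of $t$. If $\sigma(\xi+u)=\sigma(\xi)$ for all $\xi\in X$ and $u\in U$, then $\dim U+\dim X\le\dim H$.
\end{proposition}

\begin{proof}
Choose $r_0$ so that $t^{r_0}$ preserves $U$ and $X$ and is congruent to the identity modulo $\ell^2$ on the lattices. Put $r=r_0\ell^j$. Let $G_r$ be the group of $t^r$-invariant $\ell$-characters, and let $U_r,X_r$ be the subgroups coming from $U,X$. No eigenvalue of $t^{r_0}$ equals one, so
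\[|U_r|=|\det(t^r-1\mid U)|_\ell^{-1}=c_U\,\ell^{j\dim U}\]
with $c_U$ independent of $j$. The same holds for $X_r$ and $G_r$. The linking forms of the covers $M_r$ add up to a non-singular form $\lk$ on $G_r$.

We claim that the values of $\lk$ on $X_r\times U_r$ have order bounded independently of $j$. Integrating the step functions and using (R3), we have for $\eta\in G_r$ that
\[\exp(2\pi i\,r\sigma(\eta))=\exp(\pm4\pi i\lk(\eta,\eta))\,w.\]
Here $w$ is a product of boundedly many elements of $E_r(\eta)\cup E_r(0)$ and their inverses, where $E_r$ now denotes the union over the knots.

Fix $\xi\in X_r$ and $u\in U_r$, and put $\zeta:=\exp(8\pi i\lk(\xi,u))$. For $k$ prime to $\ell$, let $\gamma_k$ be an automorphism of $\mathbb{C}$ which raises roots of unity of $\ell$-power order to the $k$th power. Then $E_r(k\eta)=\gamma_kE_r(\eta)$. The hypothesis gives $\sigma(k\xi+ku)-\sigma(k\xi)-\sigma(ku)=0$. Hence $\zeta^{k^2}=\gamma_k(w_k)$, where $w_k$ is a product of boundedly many elements of
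\[E_r(\xi+u)\cup E_r(\xi)\cup E_r(u)\cup E_r(0)\]
and their inverses. Thus $\zeta^k=w_k$ takes boundedly many values as $k$ varies. This bounds the order of $\zeta$ and proves the claim.

So $qU_r$ is orthogonal to $X_r$ for some $q\ge1$ independent of $j$, and therefore $|U_r||X_r|\le q^{\dim H}|G_r|$. Let $j$ tend to infinity.
\end{proof}

\section{Metabolisers in Solvable Covers}\label{sec:pairing}

The goal of this section is the following rigidity theorem. We use the notation of Lemma \ref{lemma:duality}.

\begin{theorem}\label{thm:pairing}
Let $n\ge1$, let $W$ be an $(n+1)$-solution for a tuple of non-cyclotomic knots, and let $\psi$ be a peripherally cyclic coefficient system of depth $n$. Put $N_b:=\cP\cap H_b$ and $B_b:=N_b^\perp/N_b$, the orthogonal complement being taken in $H_b$. Then there are $\G$-equivariant orthogonal decompositions
\[B_b=\bigoplus_{b'\ne b}B_{bb'}\]
such that $\cP/\bigoplus_bN_b$ is the direct sum, over unordered pairs $\{b,b'\}$, of graphs of anti-isometries $B_{bb'}\xrightarrow{\simeq}B_{b'b}$.
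\end{theorem}

The plan is to show that large pieces of $\wt W$ have small signature defect. Since $\G$ is amenable, this gives identities between averaged signatures, to which we apply Proposition \ref{prop:nondegenerate}.

\subsection{Signatures of pieces of the cover}

Triangulate $W$ so that the capped-off Seifert surfaces and a meridian are subcomplexes. Let $D\subset\wt W$ be the union of one lift of each 4--simplex. For $\Phi\subseteq\G$, let $Y(\Phi)$ be the second derived neighbourhood of $\Phi D$. Its \emph{frontier} is the closure of $\partial Y(\Phi)\setminus\partial\wt W$.

Fix a finite symmetric generating set of $\G$. Let $e(\Phi)$ be the number of elements of $\Phi$ which leave $\Phi$ upon right multiplication by some generator. There are $O(e(\Phi))$ simplices within any fixed distance of the frontier.

We next choose a prime. Represent multiples of the $l_i$ and $d_i$ by closed connected surfaces in the $\pi_r^{(n+1)}$-cover, whose images in $W$ are in general position. Use a push-off to compute $\lambda(l_i,l_i)$. Two intersection points of a pair of these surfaces which carry the same element of $\pi/\pi_r^{(n+1)}$ determine a loop, running through both surfaces, which lifts to that cover. Take these loops, together with generators for the fundamental groups of the surfaces, and project them to $\wt W$. Since $\pi_r^{(n)}\subseteq\ker\psi$, these finitely many \emph{test loops} have finite order in $H_1(\wt W;\Z)$.

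Fix a prime $\ell$ which is good for all the knots, and which divides neither these orders nor the order of the torsion in $H_1(W;\Z)$.

\begin{lemma}\label{lemma:defect}
For finite $\Phi$ and any $\ell$-character $\alpha$ of $Y=Y(\Phi)$, we have $\rho(\partial Y,\alpha)=O(e(\Phi))$, uniformly in $\Phi$ and $\alpha$.
\end{lemma}

\begin{proof}
Write $e=e(\Phi)$. Choose a subgraph $T\subset W$ which contains every vertex and collapses to a meridian. Its preimage $\wt T$ is a forest. Since $H_1(W,T;\Fl)=0$, we can select 2--simplices of $W$ whose boundaries form a basis of $C_1(W,T;\Fl)$.

By Strebel \cite{Strebel}, a map of free $\Fl\G$-modules, with $\G$ PTFA, is injective if it is so after augmentation. Hence the lifts of the selected simplices have independent boundaries in $C_1(\wt W,\wt T;\Fl)$. In $\Phi D$, the number of these lifts and the number of edges outside $\wt T$ differ by $O(e)$. Thus $b_1(Y;\Fl)=O(e)$.

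Every component of $\partial Y$ meets the frontier, so $b_0(\partial Y)=O(e)$. By duality $b_3(Y;\Fl)=O(e)$. Since $\chi(Y)=2m|\Phi|+O(e)$, inequality (\ref{eq:modl}) gives
\[\dim H_2(Y;\mathbb{C}_\alpha)\le2m|\Phi|+O(e).\]

The character $\alpha$ vanishes on every translate of a test loop which lies in $Y$ beyond a fixed distance from the frontier, because a multiple prime to $\ell$ of that loop bounds in $Y$. So for all but $O(e)$ elements $g\in\Phi$, the $g$-translates of our surfaces carry classes in $H_2(Y;\mathbb{C}_\alpha)$, and their intersection points cancel as before. The translates of the $l_i$ are mutually orthogonal, and they pair with the translates of the $d_i$ by a non-singular diagonal matrix. This gives a hyperbolic subspace of codimension $O(e)$, so $\sign_\alpha Y=O(e)$. Apply this to $\alpha$ and to the trivial character, and use (R1).
\end{proof}

\subsection{Two signature identities}

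Let $\Lambda=\bigoplus_b\Lambda_b\subset H$ be the sum of the $\Z_{(\ell)}$-lattices, and let $\ol\Lambda=\Lambda/(\Lambda\cap\cP)$ be its image in $H_1(\wt W;\Q)$. As $\T$ is divisible, any $\ell$-character on a subgroup of $\ol\Lambda$ extends to $H_1(\wt W;\Q)$, and so gives one on $\wt W$.

For finite $F\subset\B$, let $H_F$ and $\Lambda_F$ be the sums over $b\in F$, and let $\pr_F\colon H\to H_F$ be the projection. Put $\cP_F=\cP\cap H_F$, $\cQ_F=\cQ\cap H_F$ and $\sigma_F(\xi)=\sum_{b\in F}\sigma(\xi|\Lambda_b)$. For $x\in H$, let $x^\flat$ be the $\ell$-character $\omega(x,\cdot)\colon\Lambda\to\Q/\Z_{(\ell)}$. It has finite order, and it factors through $\ol\Lambda$ when $x\in\cQ$.

\begin{proposition}\label{prop:first}
Let $\xi,u\colon\ol\Lambda\to\T$ have finite order, and suppose that $u$ vanishes on $\Lambda_b$ for all $b$ outside a finite set $F$. Then $\sigma_F(\xi+u)=\sigma_F(\xi)$.
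\end{proposition}

\begin{proof}
Let $\delta$ be the difference of the two sides. Choose $a$ so that $\xi$ and $u$ lie in the compact group $G=\Hom(\ol\Lambda,\ell^{-a}\Z/\Z)$. Choose $t\in\G$ with $\phi(t)=1$, and a set $\B_0$ of representatives for the $\G_0$-orbits in $\B$.

Given $L$, let $\Phi_0\subset\G_0$ be a F{\o}lner set, sufficiently right invariant in terms of $L$, and put $\Phi=\{gt^k\mid g\in\Phi_0,\ 0\le k<L\}$. With constants independent of $L$, we have $e(\Phi)=O(|\Phi_0|)$, and $\partial Y(\Phi)$ differs in $O(|\Phi_0|)$ simplices from the union of the segments $\wt M_b[0,L]$ for $b\in\Phi_0\B_0$. Lemmas \ref{lemma:segments} and \ref{lemma:defect} give
\begin{equation}\label{eq:slab}
L\,\sigma_{\Phi_0\B_0}(\alpha)=O(|\Phi_0|)\quad\text{for all }\alpha\in G.
\end{equation}

Choose $\alpha\in G$ at random for the Haar measure. The probability $\varepsilon>0$ that $\alpha$ agrees with $g\xi$ on $\Lambda_{gF}$ is independent of $g$. We may assume that at least half of the $g\in\Phi_0$ satisfy $gF\subseteq\Phi_0\B_0$. Each $gF$ meets at most $|F|^2$ of the $\G_0$-translates of $F$. So there are $\alpha\in G$ and $I\subseteq\Phi_0$, with $|I|\ge\varepsilon|\Phi_0|/(2|F|^2)$, such that the sets $gF$ for $g\in I$ are disjoint subsets of $\Phi_0\B_0$ on which $\alpha$ agrees with $g\xi$.

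Apply (\ref{eq:slab}) to $\alpha$ and to $\alpha+\sum_{g\in I}gu$, and subtract. We obtain $L|I|\delta=O(|\Phi_0|)$. Thus $L\delta$ is bounded independently of $L$, and $\delta=0$.
\end{proof}

Characters of finite order cannot see the infinitely $\ell$-divisible elements of $\ol\Lambda$. The second identity deals with these. A random character will now resemble $\xi$ only on rare stretches of the boundary, so we must confine $u$ to those stretches. We do this by cutting holes in $\wt W$.

\begin{proposition}\label{prop:second}
Let $F\subset\B$ be finite and fixed pointwise by some $\tau\in\G$ with $\phi(\tau)>0$. Let $u=x^\flat$ with $x\in H_F\cap(\cP+\Lambda)$, and let $\xi\colon\Lambda_F\to\T$ vanish on $\Lambda_F\cap\cP$. Then $\sigma_F(\xi+u)=\sigma_F(\xi)$.
\end{proposition}

\begin{proof}
Again let $\delta$ be the difference. Choose $p\in\cP$ with $p-x\in\Lambda$, so that $p^\flat=u$. Take $\Omega$ and $c$ from Lemma \ref{lemma:duality}, and reduce $c$ to an $\ell$-character. Enlarge $\Omega$ so that it meets $\wt M_b$ for every $b\in F$, and so that each non-empty intersection with a boundary component is the segment $[-a,a]$.

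Replace $\tau$ by a power which fixes $u$ and for which $L:=\phi(\tau)$ is large. The implied constants below do not depend on $L$. Put
\[v:=c-\tau c,\qquad E:=\bigsqcup_{b\in F}\wt M_b[a,L-a].\]
Then $v$ is an $\ell$-character of $\wt W\setminus(\Omega\cup\tau\Omega)$. It equals $u$ on $E$, and it vanishes on all boundary segments disjoint from $\Omega\cup E\cup\tau\Omega$.

Choose a finite $\Phi_1\subset\G$ such that $Y(\G\setminus\Phi_1)$ misses $\Omega$, and put $\Theta=\Phi_1\cup\tau\Phi_1$. In $\partial Y(\G\setminus\Theta)$, choose a compact submanifold $E^+$, bounded by lifted Seifert surfaces, which contains the frontier and all that remains of $E$. We can take $E^+$ to consist of $E$, shortened by a bounded amount, and $O(1)$ further simplices. Let $Z$ be the double of $E^+$. By Lemma \ref{lemma:segments}, there is an open neighbourhood $\mathcal O$ of $\xi|E$ in $H^1(E;U(1))$ such that
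\begin{equation}\label{eq:window}
\rho(Z,\gamma)=L\delta+O(1)
\end{equation}
whenever $\gamma$ restricts to $\beta+u$ and $\beta$ on the two shortened copies of $E$, with $\beta\in\mathcal O$.

Choose $\alpha$ at random in the compact group $\Hom(H_1(\wt W;\Q),U(1))$. The event that $(g^{-1}\alpha)|E\in\mathcal O$ is open, and it is non-empty because $\xi$ extends. Its probability is therefore positive, and is independent of $g\in\G$. Hence there is an $\varepsilon=\varepsilon(L)>0$ such that every sufficiently invariant F{\o}lner set $\Phi\subset\G$ admits a character $\alpha$ and a subset $I\subseteq\Phi$ with the following properties:
\begin{itemize}
\item $|I|\ge\varepsilon|\Phi|\ge e(\Phi)$;
\item $(g^{-1}\alpha)|E\in\mathcal O$ for every $g\in I$;
\item the sets $g(E\cup E^+\cup\Theta D\cup\Omega\cup\tau\Omega)$, $g\in I$, lie in $Y(\Phi)$, far from one another and from its frontier.
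\end{itemize}
On $Y(\Phi)$ the character $\alpha$ factors through a finitely generated free abelian group. We can therefore perturb it to an $\ell$-character of $Y(\Phi)$, preserving these properties.

Put $Y=Y(\Phi\setminus I\Theta)$. Both $\alpha$ and $\alpha':=\alpha+\sum_{g\in I}gv$ are $\ell$-characters of $Y$, and $e(\Phi\setminus I\Theta)=O(|I|)$. By Lemma \ref{lemma:defect},
\[\rho(\partial Y,\alpha')-\rho(\partial Y,\alpha)=O(|I|).\]

Now $\partial Y$ is made up of the pieces $gE^+$, a piece $Z_0$ with $O(|I|)$ simplices near the frontier of $Y(\Phi)$, and a union $Z_1$ of $O(|I|)$ segments on which $\alpha=\alpha'$. Cut $(\partial Y,\alpha')\sqcup(-\partial Y,\alpha)$ along both copies of $\partial Z_1$, and reglue so as to form the doubles of all these pieces. By Lemma \ref{lemma:paste}, this changes $\rho$ by $O(|I|)$.

The double of $Z_1$ has $\rho=0$, by its orientation reversing symmetry. The double of $Z_0$ contributes $O(|I|)$, by (R4). Each $gZ$ contributes $L\delta+O(1)$, by (\ref{eq:window}). So $|I|L\delta=O(|I|)$, and letting $L$ grow gives $\delta=0$.
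\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairing}]
We first prove the statement with $\cQ$ in place of $\cP$, and then show that $\cP=\cQ$. Since $\cQ=\cQ^\perp$, we have $\pr_F\cQ=\cQ_F^\perp$ in $H_F$ for every finite $F$. For now put
\[N_b:=\cQ_{\{b\}},\qquad S_{bb'}:=\pr_b\cQ_{\{b,b'\}},\qquad S_b:=N_b+\sum_{b'\ne b}S_{bb'}\subseteq N_b^\perp.\]

\emph{Step 1: $S_b=N_b^\perp$.} By Proposition \ref{prop:first} with $\xi=0$,
\begin{equation}\label{eq:sum}
\sum_{b'\in\B}\sigma(q_{b'}^\flat)=0\quad\text{for all }q\in\cQ.
\end{equation}
Let $v\in H_b$ be orthogonal to $S_b$. Then $v\in N_b^\perp=\pr_b\cQ$, so $v=y_b$ for some $y\in\cQ$, supported on a finite set $F\ni b$. For each $b'\in F\setminus\{b\}$, the vector $(v,0)$ is orthogonal to $\cQ_{\{b,b'\}}$. Hence some $y^{b'}\in\cQ$ has $b$-component $v$ and $b'$-component $0$.

Apply the difference operators in the directions $y$ and $y^{b'}$ to (\ref{eq:sum}). The first kills the terms outside $F$, and the others kill the terms in $F\setminus\{b\}$. What remains says that for $x\in N_b^\perp$, the function $k\mapsto\sigma((x+kv)^\flat)$ on $\Z$ is a polynomial. It is also periodic, so it is constant.

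A rational subspace of $H_b^*$ and its $\Q_\ell$-span determine the same $\ell$-characters. Proposition \ref{prop:nondegenerate} thus gives $\dim S_b^\perp+\dim N_b^\perp\le\dim H_b$, and so $S_b=N_b^\perp$.

\emph{Step 2: the structure of $\cQ$.} Put $B_{bb'}=S_{bb'}/N_b$. As $\cQ$ is isotropic, these subspaces of $N_b^\perp/N_b$ are mutually orthogonal. By Step 1 they span, so they form an orthogonal direct sum of non-singular subspaces. The quotient $\cQ_{\{b,b'\}}/(N_b\oplus N_{b'})$ is the graph of an anti-isometry $B_{bb'}\to B_{b'b}$. The sum of these graphs is its own orthogonal complement in $\bigoplus_bN_b^\perp/N_b$, so it equals $\cQ/\bigoplus_bN_b$.

It remains to prove that $\cQ_F=\cP_F$ when $F=\{b\}$, and when $F=\{b,b'\}$ with $B_{bb'}\ne0$. The stabiliser of $b$ permutes the finitely many such $b'$. So in both cases $F$ is fixed pointwise by some $\tau$ with $\phi(\tau)>0$.

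\emph{Step 3: $\cQ_F\subseteq\cP+\Lambda$.} Let $C_a$ be the kernel of $\Lambda_F\otimes\Z_\ell\to\ol\Lambda/\ell^a\ol\Lambda$, and put $C=\bigcap_aC_a$. This is $\tau$-invariant. For $p\in\cP\cap\Lambda$, the functional $\omega(p,\cdot)$ factors through a homomorphism $\ol\Lambda\to\Z_{(\ell)}$, so it vanishes on $C$. Therefore $C\subseteq\cQ_F\otimes\Q_\ell$.

Let $X\subseteq H_F^*$ be the annihilator of $C$. The $\ell$-character defined by an element of $X$ has an open kernel containing $C$. By compactness this kernel contains some $C_a$, so the character extends to a character of finite order on $\ol\Lambda$. Proposition \ref{prop:first} now verifies the hypothesis of Proposition \ref{prop:nondegenerate}, with $U$ the span of $\omega(\cQ_F,\cdot)$. Hence $C$ has rank $\dim\cQ_F$. For $x\in\cQ_F$ and large $a$ we thus have $\ell^ax\in C\subseteq C_a$, which says that $x\in\cP+\Lambda$.

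\emph{Step 4: $\cQ_F=\cP_F$.} Keep the same $U$, and let $X$ be the annihilator of $\cP_F$. By Step 3, Proposition \ref{prop:second} verifies the hypothesis of Proposition \ref{prop:nondegenerate}. So $\dim\cQ_F\le\dim\cP_F$, as required.
\end{proof}

\section{Splitting a Solution}\label{sec:splitting}

We now show that if the metaboliser of a solution splits, which is a condition on classical Alexander modules only, then each of the two knots has a solution of its own.

\begin{theorem}\label{thm:splitting}
Let $n\ge1$, and let $W$ be an $(n+1)$-solution for $(K,J)$, with $J$ non-cyclotomic. Suppose that $P(W)=P_K\oplus P_J$, with $P_K\subseteq H_K$ and $P_J\subseteq H_J$. Then $K,J\in\F^r_{(n)}$.
\end{theorem}

This implies Theorem \ref{thm:coprime}, because every submodule of a sum of two modules with coprime orders splits.

The idea is to cap off $M_J$ with a manifold whose fundamental group is $\Z$. The intersection form of the cap is singular, and the kernel in the cover of $W$ supplies the missing classes. Theorem \ref{thm:pairing} shows that the enlarged form is defined over a group acting on a tree, whose $L$-theory is known.

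\begin{proof}
Since $\Omega_3(S^1)=0$, there is a 4--manifold $V$ with $\partial V=-M_J$ and with $\pi_1(V)\cong\Z$ generated by the meridian. After connected sums with $\pm\mathbb{CP}^2$, its rational intersection form is hyperbolic. The module $C:=H_2(V;\Q[t^{\pm1}])$ is free of rank $\chi(V)$, and its intersection form presents the Blanchfield form, up to sign:
\[0\to C\xrightarrow{\lambda}C^*=H_2(V,\partial V;\Q[t^{\pm1}])\xrightarrow{\partial}H_J\to0.\]
Put $U=W\cup_{M_J}V$ and $\G=\pi_1(U)/\pi_1(U)_r^{(n)}$. The induced map $\psi\colon\pi_1(W)\to\G$ is a coefficient system of depth $n$, and $\pi_1(M_J)$ has cyclic image $\langle t\rangle$. We shall prove that $U$ becomes an $(n)$-solution for $K$ after connected sums with $S^2\times S^2$.

\emph{The kernel over $M_J$.} The double $W'=W\cup_{M_K}-W$ is an $(n+1)$-solution for $(J,-J)$. Its relation contains the Lagrangian $P_J\oplus P_J$, and so equals it. Composing $\psi$ with the folding map $W'\to W$ gives a peripherally cyclic coefficient system on $W'$, to which Theorem \ref{thm:pairing} applies.

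Suppose that $b$ lies over $M_J$ and $b'$ lies over $-M_J$. Projection to the infinite cyclic cover identifies $H_b$ isometrically with $H_J$, and it sends $\cP$ into $P_J\oplus P_J$. So $B_{bb'}$ is isotropic. It is also non-singular, so it vanishes.

Thus the components over $M_J$, which are indexed by $\G/\langle t\rangle$, are paired only with one another. Their subspaces $N_b$ and graphs generate a submodule $\cP_J\subseteq\Q\G\otimes H_J$. By folding, $\cP_J$ dies in $H_1(W;\Q\G)$. Here and below, tensor products with $H_J$, $C$ and $C^*$ are over $\Q[t^{\pm1}]$.

\emph{A group acting on a tree.} Join $b,b'\in\G/\langle t\rangle$ by an edge when $B_{bb'}\ne0$. This gives a locally finite graph. Let $\cT$ be the universal cover of the component containing the base vertex. Let $\Pi$ be the group of pairs consisting of an element of $\G$ preserving this component and a lift of its action to $\cT$. Then $\Pi$ is an extension of a subgroup of $\G$ by a free group, so it is torsion-free. It acts transitively on the vertices of $\cT$, with stabiliser $\langle t\rangle$.

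Choose $k>0$ so that $z=t^k$ fixes all neighbours of the base vertex. Comparing values of $\phi$, we see that $z$ is the $k$th power of the generator of the stabiliser of each neighbour. By induction $z$ fixes all of $\cT$. It is the only element with $\phi=k$ to do so, and is therefore central.

The group $\Pi$ acts freely, properly and cocompactly on $\cT\times\R$, through $\phi$ on the second factor. So it is a CAT(0) group with a 2--dimensional classifying space. By Bartels and L\"uck \cite{BL}, $\wt K_i(\Q\Pi)=0$ for $i\le0$, and the assembly map $H_0(B\Pi;\mathbf{L}(\Q))\to L_0(\Q\Pi)$ is an isomorphism. Since $L_{-1}(\Q)=L_{-2}(\Q)=0$, the augmentation induces an isomorphism
\begin{equation}\label{eq:FJ}
L_0(\Q\Pi)\xrightarrow{\simeq}L_0(\Q)
\end{equation}
of Witt groups of non-singular Hermitian forms on stably free modules.

\emph{A non-singular form.} The module $\Q\Pi\otimes H_J$ is a sum of copies $H_v$ of $H_J$, indexed by the vertices of $\cT$. Lift the subspaces $N_b$ and the anti-isometries to $\cT$. They generate a $\Pi$-invariant subspace $\cP_\Pi=\cP_\Pi^\perp$, which maps into $\cP_J$. Define
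\[\cL:=\partial^{-1}(\cP_\Pi)\subseteq\Q\Pi\otimes C^*.\]

The quotient $(\Q\Pi\otimes C^*)/\cL$ has a filtration with two factors. One is $\bigoplus_vH_v/N_v^\perp$. The other is the sum, over the edges of $\cT$, of $B_{vv'}\oplus B_{v'v}$ modulo the graph. Stabilisers of vertices and of unoriented edges are infinite cyclic. So each factor is a finite sum of modules induced from finite dimensional modules over infinite cyclic groups. The quotient therefore has a resolution $0\to\Q\Pi^a\to\Q\Pi^a$ for some $a$. By Schanuel's lemma, $\cL$ is stably free of rank $\chi(V)$.

Invert the non-zero polynomials in the central element $z$. Then $\lambda$ becomes invertible, and so extends to a form on $\Q\Pi\otimes C^*$ with values in the localised ring. The expansions of $\lambda(x,y)$ in $z$ and in $z^{-1}$ differ by $\pm\sum_{g\in\Pi}\omega(\partial x,g\partial y)g$, and $\lambda(x,y)$ lies in $\Q\Pi$ exactly when they agree. Since $\cP_\Pi=\cP_\Pi^\perp$, it follows that
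\[\cL=\{x\in\Q\Pi\otimes C^*\mid\lambda(x,\cL)\subseteq\Q\Pi\}.\]
A homomorphism $\cL\to\Q\Pi$ is determined by its restriction to $\Q\Pi\otimes C$, as the quotient is $\Q[z^{\pm1}]$-torsion. That restriction is given by pairing with an element of $\Q\Pi\otimes C^*$. Hence $\lambda$ is non-singular on $\cL$.

The augmentation of $\cL$ has dimension $\chi(V)$ and receives an isometric map from the non-singular space $H_2(V;\Q)$, so it is hyperbolic. By (\ref{eq:FJ}), $\cL$ becomes hyperbolic after adding some number $h$ of hyperbolic planes.

\emph{Returning to $U$.} An element $x\in\cL$ determines a class in $H_2(V,\partial V;\Q\G)$ with boundary in $\cP_J$. Cap it off with a normalised relative cycle in $\wt W$, to obtain a class in $H_2(U;\Q\G)$. As $H_*(M_J;\K)=0$, there is an orthogonal decomposition
\[H_2(U;\K)=H_2(W;\K)\oplus H_2(V;\K),\]
and our class has components $(0,x)$. So these classes are orthogonal to the $l_i,d_i$ of $W$, and their intersection numbers are the images in $\Q\G$ of those in $\cL$.

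A hyperbolic basis of the stabilised form, together with the $l_i,d_i$, now satisfies Definition \ref{defn:solution} for $U\,\sharp\,h(S^2\times S^2)$, whose Euler characteristic is $\chi(W)+\chi(V)+2h$. Thus $K\in\F^r_{(n)}$. Since $K\,\sharp\,J\in\F^r_{(n)}$, also $J\in\F^r_{(n)}$.
\end{proof}

\section{A Concordance Group of Atoms}\label{sec:atoms}

In this section we break the Alexander module of a knot into pieces which no relation can subdivide, and define $\theta_n$ by counting them. Fix $n\ge1$. All knots are non-cyclotomic, and a \emph{relation} means an $(n+1)$-relation.

\begin{definition}
A \emph{reduced knot} is a pair $X=(K,N)$, where $N$ has the largest dimension among the subspaces $P\cap H_K$, as $P$ ranges over all relations with $K$ as an entry. Put $B_X=N^\perp/N$ and $-X=(-K,N)$. A \emph{reduced relation} on $(X_1,\dots,X_s)$ is a relation on the underlying knots which contains $\bigoplus N_i$.
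\qed\end{definition}

Suppose that $N=P\cap H_K$. Contracting $P\oplus\ol P$ along all the other entries shows that
\[e_X:=\{(x,x')\in N^\perp\oplus N^\perp\mid x+x'\in N\}\]
is a relation on $(K,-K)$. By contracting with the $e_{X_i}$, we can turn any relation into a reduced one. Sums and contractions of reduced relations are reduced.

We regard a reduced relation $P$ as a Lagrangian in $\bigoplus B_{X_i}$. By maximality of the $N_i$,
\begin{equation}\label{eq:reduced}
P\cap B_{X_i}=0\quad\text{for every }i.
\end{equation}
Theorem \ref{thm:pairing}, with $\G=\Z$, gives orthogonal decompositions $B_{X_i}=\bigoplus_{j\ne i}B_{ij}$ for which $P$ is a sum of graphs.

\begin{definition}
A reduced relation $P$ on $(X,-Y,\dots)$ determines an isometry from $B_{12}\subseteq B_X$ to $B_{21}\subseteq B_Y$, which sends $x$ to $y$ when $(x,-y,0,\dots,0)\in P$. We call such a partially defined map a \emph{matching} from $X$ to $Y$. A \emph{piece} of $X$ is the domain of a matching, and an \emph{atom} is a minimal non-zero piece.
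\qed\end{definition}

Identity maps, inverses of matchings and composites of matchings are matchings: use $e_X$, $\ol P$ and contraction respectively. So the identity map of a piece is a matching, and intersections of pieces are pieces. It also follows that a matching carries the atoms in its domain to atoms.

\begin{lemma}\label{lemma:atoms}
The space $B_X$ is the orthogonal direct sum of its atoms. In the decomposition of $B_X$ given by any reduced relation, each summand is a sum of atoms.
\end{lemma}

\begin{proof}
Let $A$ be a piece, and let $B_X=\bigoplus_kB'_k$ come from a reduced relation $P'$. We claim that $A=\bigoplus_k(A\cap B'_k)$.

The piece $A$ is the range of a matching $\iota$, coming from a reduced relation $P$ on $(Y,-X,\dots)$. Contract $P\oplus P'$ along $X$, and consider the new decomposition of $B_Y$. By (\ref{eq:reduced}), the summands belonging to the other entries of $P$ are unchanged. The summand belonging to the $k$th entry of $P'$ is $\iota^{-1}(A\cap B'_k)$. All the summands together span $B_Y$, which proves the claim.

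Hence each atom lies in a single $B'_k$. Taking $P'$ to be a relation defining another atom shows that distinct atoms are orthogonal. The claim also splits any non-zero piece which is not an atom into smaller pieces. By induction on dimension, every piece is a sum of atoms.
\end{proof}

An atom $A$ of $X$ is also an atom of $-X$, and as such is denoted $-A$. The key point is that the atoms of a single reduced knot never cancel.

\begin{lemma}\label{lemma:nocancel}
If $A$ and $A'$ are distinct atoms of $X$, then no matching from $X$ to $-X$ carries $A$ onto $-A'$.
\end{lemma}

\begin{proof}
Let $s$ be the involution of $B_X\oplus B_X$ which exchanges the two copies of $A'$ and fixes their orthogonal complement. We first realise $s$ by a relation.

Choose a reduced relation $P$ on $(X,Y,\dots)$ with $B_{12}=A'$, and take copies $P_1,P_2,\ol P_1,\ol P_2$. Contract the second entry of $P_1$ with that of $\ol P_2$, and the second entry of $P_2$ with that of $\ol P_1$. Contract each later entry of $P_i$ with the same entry of $\ol P_i$. The result is a reduced relation on $(X,X,-X,-X)$ containing $\{(v,-s(v))\}$.

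A matching as in the statement would give a reduced relation on $(X,X,\dots)$ containing $(a,a',0,\dots,0)$, with $0\ne a\in A$ and $a'\in A'$. Contracting it with the relation for $s$ gives a reduced relation containing $(a+a',0,0,\dots,0)$. This contradicts (\ref{eq:reduced}).
\end{proof}

\begin{definition}
Call two atoms, of possibly different reduced knots, \emph{equivalent} if a matching carries one onto the other. Let $\A_n$ be the abelian group generated by the equivalence classes, subject to $[-A]=-[A]$. For a reduced knot $X$, let $\theta_n(X)\in\A_n$ be the sum of the classes of its atoms.
\qed\end{definition}

The group $\A_n$ has a summand $\Z$ for each pair of distinct classes exchanged by $A\mapsto-A$, and a summand $\Z_2$ for each fixed class.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemma:atoms}, a reduced relation on $(X_1,\dots,X_s)$ pairs off the atoms of its entries, each with one of the opposite class. So $\sum\theta_n(X_i)=0$ whenever the underlying knots have an $(n+1)$-solution. Applying this to Lemma \ref{lemma:relations}(1), we see that $\theta_n(K,N)$ depends only on $K$ and is additive under connected sum. Applying it with $s=1$, we see that $\theta_n$ vanishes on $\F^r_{(n+1)}$, and in particular on slice knots. Thus $\theta_n\colon\C^\circ\to\A_n$ is a homomorphism, and the first inclusion holds.

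Suppose that $\theta_n(K)=0$, and let $X=(K,N)$ be a reduced knot. If $X$ had any atoms, then two distinct ones would have opposite classes, contrary to Lemma \ref{lemma:nocancel}. So $B_X=0$, and $e_X=N\oplus N$ is a split $(n+1)$-relation on $(K,-K)$. By Theorem \ref{thm:splitting}, $K\in\F^r_{(n)}$. This is the second inclusion.

Now put $G=\C^\circ/(\C^\circ\cap\F^r_{(\omega)})$. The $\theta_n$ are defined on $G$ and together they are injective. So the torsion subgroup of $G$ is the subgroup $G[2]$ of elements killed by $2$.

Let $\|K\|_n$ be the sum of the absolute values of the $\Z$-coordinates of $\theta_n(K)$. This is at most $\dim H_K$, whatever the value of $n$. Therefore $\|K\|:=\sup_n\|K\|_n$ is finite. It is integer valued, subadditive and homogeneous, and it vanishes exactly on $G[2]$.

Let $G'\subseteq G/G[2]$ have finite rank. The norm extends to a continuous seminorm on $G'\otimes\R$, and is at least one on the non-zero elements of $G'$. So $G'$ is discrete in $G'\otimes\R$, and hence is free. By Pontryagin's criterion, a countable torsion-free abelian group is free if its subgroups of finite rank are free \cite[Theorem~19.1]{Fuchs}. Thus $G$ is the direct sum of $G[2]$ and a free abelian group.

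It remains to see that both summands have infinite rank, and classical invariants suffice, since knots in $\F^r_{(1)}$ have metabolic rational Blanchfield forms. Knots with Alexander polynomials $kt^2-(2k-1)t+k$, for $k\ge2$, are non-cyclotomic and have linearly independent signature functions. The amphichiral two-bridge knots of genus one have the distinct irreducible polynomials $k^2t^2-(2k^2+1)t+k^2$, for $k\ge1$. They are non-cyclotomic, and by the Fox-Milnor condition they are independent elements of order two. Therefore $G\cong\Z^\infty\oplus\Z_2^\infty$.
\end{proof}

\end{document}
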